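\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\rank{{\rm rank}\,}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{exampl}{Example}

\begin{document}
\title{The number of matrices in a finite orbit\\ of the braid group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The search for algebraic isomonodromic deformations leads to a question about
tuples of matrices. Consider a Fuchsian system
\begin{equation}
\frac{dy}{dx}=\sum_{i=1}^n\frac{R_i}{x-t_i}\,y,\qquad \sum_{i=1}^n R_i=0,
\end{equation}
with monodromy matrices $A_1,\dotsc,A_n$, $A_1\dotsm A_n=1$. The monodromy stays
constant when the residues depend on the poles according to Schlesinger's
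equations. Continuation of a solution along a braid of the poles transforms the
tuple by the moves
\begin{equation}\label{hurwitz}
\sigma_i:(\dotsc,A_i,A_{i+1},\dotsc)\mapsto(\dotsc,A_iA_{i+1}A_i^{-1},A_i,\dotsc).
\end{equation}
An algebraic solution therefore gives a tuple whose conjugacy class has a finite
orbit. The converse holds under mild assumptions~\cite{Co}.

For reflections with a symmetric Gram matrix the finite orbits come from finite
Coxeter groups. This is due to Dubrovin and Mazzocco~\cite{DM} for triples and to
Stefanov~\cite{St} in general; see also Michel~\cite{Mi}. For $2\times2$ matrices
the classification was carried out in \cite{LT,Di,Ty,LLL,BM}. Its most visible
outcome is that a finite orbit with Zariski dense monodromy has at most six
non-scalar matrices. For solutions pulled back from a curve this bound comes from
Diarra's count of parameters~\cite{Di}. Much less has been published about larger
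matrices; fixed points in $PU(2,1)$ are studied in~\cite{BLM}. One new difficulty
is that a solution can now be pulled back from a variety of any dimension, and such
varieties cannot be listed.

We show that the number six governs all ranks and all dimensions. Let the $A_i\ne1$
generate a Zariski dense subgroup of a semisimple group $G$ of adjoint type, and
let their orbit be finite. Denote by $N_i\le\infty$ the order of $A_i$, and by
$\delta$ the least dimension of a variety from which the solution is pulled back.
Our main result, Theorem~\ref{main}, is
\begin{equation}\label{mainineq}
\sum_{i=1}^n\frac1{\min(N_i,6)}\le\delta,\qquad\text{in particular}\quad n\le6\delta .
\end{equation}
The size of the matrices does not enter, and $n=6\delta$ is attained for every
$\delta$.

For simple $G$, the factorization theorem of Jost and Zuo turns this into
\begin{equation}
n\le 6\,\rank G
\end{equation}
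for every finite orbit which is not both rigid and integral. This covers all
continuous families of finite orbits and all algebraic solutions with an
irrational exponent, and the linear order of growth is optimal. For the remaining
orbits we obtain a quadratic bound, $n\le6\lfloor r^2/4\rfloor$ for $G=PGL_r$,
unless they are of Shimura type (Theorem~\ref{groups}). For that last class we
prove \eqref{mainineq} but no bound in terms of $G$ alone.

The inequality rests on a theorem about arbitrary local systems. Let a local
system on an open part of a smooth projective variety $Z$ have monodromy of order
$m(P)$ around the divisor $P$, and suppose that it is not virtually solvable on the
fibres of any fibration. Theorem~\ref{gap} states that
\begin{equation}\label{gapdiv}
K_Z+\sum_P\Bigl(1-\frac1{\min(m(P),6)}\Bigr)P\quad\text{is pseudo-effective.}
\end{equation}
For curves this is the familiar fact that a hyperbolic orbifold does not become
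spherical when its cusps and its cone points of large order are given the order
six. The modular orbifold $(2,3,\infty)$ is extremal. For varieties with a big
local system with semisimple monodromy group it was known that $K_Z$ plus the
reduced boundary is big~\cite{CDY}. For ball quotients by neat lattices an explicit
part of the boundary can be removed by hyperbolic geometry~\cite{BT}. For general
pairs of log general type the removable part can be doubly exponentially small in
the dimension, as is shown by $d+2$ general hyperplanes in $\P^d$ with the orders
$2,3,7,43,\dotsc,\infty$. By \eqref{gapdiv}, non-solvable monodromy restores the
constant of dimension one.

The minimal model program reduces \eqref{gapdiv} to a statement on Fano pairs: one
may delete from them all boundary components of coefficient larger than $5/6$
without creating non-solvable monodromy (Theorem~\ref{fano}). The resulting open
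variety may be of log general type, so this is not covered by the results on
special varieties~\cite{CDY,CDHP}. The proof is an induction which alternates
between Fano pairs and singular points, a scheme taken from Xu~\cite{Xu} and
Braun~\cite{Br}. The number $5/6$ enters twice, as the threshold of
$(2,3,\infty)$ and as the log canonical threshold of a cusp. We adapt to orbifolds
the argument of Abhyankar, Fulton~\cite{Fu} and Nori~\cite{No} on nodal curves,
and we finish with a nef divisor supplied by non-abelian Hodge theory. The passage
from \eqref{gapdiv} to \eqref{mainineq} is an infinitesimal form of Diarra's count.

\section{Action of the braid group}

All varieties are complex and irreducible. A {\it fibration} is a dominant rational
map with connected general fibre.

Let $G$ be a connected semisimple group with trivial centre. By a {\it finite
orbit of length $n$} in $G$ we mean a tuple $(A_1,\dotsc,A_n)$ of elements
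different from $1$, with product $1$, which generates a Zariski dense subgroup and
whose conjugacy class has a finite orbit under \eqref{hurwitz}.

Let $\Lambda$ be a subgroup of finite index in the pure braid group which fixes
this class. Let $M$ be the corresponding finite covering of the space of $n$
distinct points $t_1,\dotsc,t_n\in\C$. Put
\begin{equation}
D_i=\{x=t_i\}\subset\P^1\times M,\qquad D=\sum D_i,\qquad X=(\P^1\times M)\setminus D .
\end{equation}
The section $x=\infty$ makes $\pi_1(X)$ the semidirect product of the group of the
punctured line with $\Lambda$. Each braid in $\Lambda$ acts on the tuple as
conjugation by a unique element of $G$. Hence the tuple extends to a representation
$\rho_X:\pi_1(X)\to G$.

\begin{defn}
The {\it dimension} $\delta$ of the finite orbit is the least dimension of a
variety $Z$ such that, on a dense Zariski open set, $\rho_X$ is the pull-back of a
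$G$-local system by a rational map $X\dashrightarrow Z$.
\end{defn}

By Stein factorization the map can be taken to be a fibration. Koll\'ar's
Shafarevich map \cite[Ch.~3]{Ko1} is a fibration with finite monodromy on its
general fibre, which contracts every subvariety with finite monodromy through a
very general point. A finite normal subgroup of $\rho_X(\pi_1(X))$ is trivial, so
$\delta$ is the dimension of the base of this map. In particular $\delta$ does not
change when $X$ is replaced by a generically finite covering.

\section{Local systems and their boundaries}

We use the terminology and the basic facts of \cite{Ko2} on klt and plt pairs. A
{\it Fano pair} is a projective klt pair $(Z,\Theta)$, with $\Theta$ an effective
$\Q$-divisor, such that $-(K_Z+\Theta)$ is ample.

\subsection{The boundary divisor}

A {\it local system} on a normal projective variety $Z$ will mean a representation
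$\rho$ of $\pi_1(U)$ in a complex linear algebraic group, where $U\subset Z$ is a
smooth dense Zariski open set. Shrinking $U$ does not change the image of $\rho$,
the {\it monodromy group}, so $\rho$ lives on every birational model of $Z$. After
shrinking, a fibration is topologically locally trivial. Thus the monodromy group
of its general fibre is a normal subgroup, and if this subgroup is trivial then
$\rho$ descends to the base.

For a prime divisor $P$ let $A_P$ be the image of a small loop around $P$, and let
$m(P)\le\infty$ be its order.

\begin{defn}
A local system is {\it quasi-unipotent} if, for every prime divisor $P$ on every
model, some power of $A_P$ is unipotent. A linear group is {\it small} if it has a
unipotent subgroup of finite index.
\end{defn}

It is enough to check quasi-unipotence on one model in which the complement of $U$
has normal crossings. The property is preserved by pull-back and descent along
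dominant maps, by induction from finite coverings and by restriction to general
fibres. A group is small exactly when its semisimplification is finite.

Fix a rational number $\alpha$ with $\frac56<\alpha\le\frac67$. The {\it boundary}
of $\rho$ is
\begin{equation}
B(\rho)=\sum_P\min\Bigl(1-\frac1{m(P)},\,\alpha\Bigr)P=B_0+\alpha\Delta .
\end{equation}
Here $B_0$ collects the divisors with $m(P)\le6$, and $\Delta$ is the reduced sum of
those with $m(P)\ge7$.

\subsection{Finite coverings}

Take a finite Galois covering of $U$ with group $H$. Compactify it to a smooth
projective $H$-variety $Y$ with normal crossing boundary and with a morphism
$q:Y\to Z$. We call $Y$ a {\it Galois model}.

By Selberg's lemma the monodromy group has a normal subgroup of finite index in
which no eigenvalue is a root of unity other than $1$. The Galois model defined by
its inverse image in $\pi_1(U)$ is called {\it neat}. For a neat model let
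$Y^\circ\subset Y$ be the complement of the divisors around which $q^*\rho$ is
non-trivial.

\begin{lem}\label{induce}
Let $Y$ be neat and let $\tau$ be a quasi-unipotent representation of
$\pi_1(Y^\circ)$. Then the induced local system $q_*\tau$ is quasi-unipotent, and
$B(q_*\tau)\le B(\rho)$.
\end{lem}
\begin{proof}
Only the inequality needs an argument. If $m(P)$ is finite, the divisors of $Y$
over $P$ have ramification index $m(P)$ and meet $Y^\circ$. So the order of
$q_*\tau$ around $P$ divides $m(P)$. If $m(P)=\infty$, the coefficient of $P$ in
$B(\rho)$ is already the largest possible.
\end{proof}

\subsection{Restriction to divisors and to fibres}

Let $\Sigma$ be a subvariety at whose general point the ambient variety is smooth
and the complement of $U$ has normal crossings. The loops around the branches
containing $\Sigma$ form a torus bundle over a dense open part of $\Sigma$, which
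maps to $U$. The image under $\rho$ of the fundamental group of this bundle is the
{\it tube group} of $\Sigma$. It is finitely generated.

For a prime divisor $P$ the element $A_P$ is central in the tube group. Divide the
Zariski closure of the tube group by that of $\langle A_P\rangle$. This gives a
local system $\rho_P$ on a dense open set $P^\circ\subset P$.

\begin{lem}\label{tube}
Let $\rho$ be quasi-unipotent. Then so is $\rho_P$. If $\rho_P$ has small monodromy
on a subvariety $\Sigma\subset P$ which meets $P^\circ$, then the tube group of
$\Sigma$ is small.
\end{lem}
\begin{proof}
On a normal crossing model, the loop in $P$ around $P\cap P'$ lifts to the loop
around $P'$. This proves the first claim. The second holds because an extension of
algebraic groups with unipotent identity components again has unipotent identity
component.
\end{proof}

\begin{lem}\label{mori}
Let $Z$ be smooth, let the complement of $U$ have simple normal crossings, and
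suppose that $K_Z+B(\rho)$ is not pseudo-effective. Then some birational model of
$Z$ has a fibration whose general fibre $F$ has positive dimension and carries a
Fano pair $(F,\Theta)$ with $B(\rho|_F)\le\Theta$.
\end{lem}
\begin{proof}
The pair $(Z,B(\rho))$ is klt. By \cite[Cor.~1.3.3]{BCHM} a minimal model program
for it ends with a Mori fibre space. No divisors are extracted, so the final
boundary is again $B(\rho)$. Restrict it to a general fibre.
\end{proof}

\section{Fano curves and singular points}

Call a local system {\it admissible} for $(Z,\Theta)$ if it is quasi-unipotent and
$B(\rho)\le\Theta$.

\begin{prop}\label{key}
An admissible local system on a Fano pair has small monodromy group.
\end{prop}

The proof, by induction on $d=\dim Z$, ends in Section~\ref{general}. The inductive
step has three parts:
\begin{itemize}
\item the monodromy near any point of $Z$ is small;
\item the proposition holds when $Z$ has Picard number one;
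\item the general case reduces to this one.
\end{itemize}

For $d=1$ we have $Z=\P^1$ and $\deg B(\rho)<2$. If $\Delta=0$, the group is a
quotient of a finite cyclic or a spherical triangle group. Otherwise one
coefficient equals $\alpha$ and the others have sum less than
$\frac76=\frac12+\frac23$. Then either there are at most two singular points, or
there are three and two of them have order two. In both cases some
$\langle A_P\rangle$ has index at most two, and the group is small.

From now on $d\ge2$, and Proposition~\ref{key} is assumed in smaller dimensions.

\begin{lem}\label{local}
Let $\rho$ be admissible for a projective klt pair $(Z,\Theta)$ of dimension $d$.
Let $N$ be a small neighbourhood of a point $z$. Then
$\Gamma_z=\rho(\pi_1(N\cap U))$ is small.
\end{lem}
\begin{proof}
By \cite[Lemma~1]{Xu} there is a projective birational morphism $Z_1\to Z$, an
isomorphism outside $z$, whose fibre over $z$ is a $\Q$-Cartier prime divisor $E$
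with the following properties. If $\Theta_1$ is the strict transform of $\Theta$,
then $(Z_1,E+\Theta_1)$ is plt and $(E,{\rm Diff}_E\Theta_1)$ is a Fano pair.

Let $Q$ be a prime divisor of $E$ and take a general surface transversal to it. The
plt condition says that this surface is locally $V/\mu_k$, where $V$ is a ball in
$\C^2$, the cyclic group $\mu_k$ acts freely outside the origin, and $E$ lifts to a
coordinate axis $E_V$. The coefficient of $Q$ in the different is
\begin{equation}\label{diff}
1-\frac1k+\frac{\Theta_V\cdot E_V}{k}<1 ,
\end{equation}
where $\Theta_V$ is the lift of $\Theta_1$. The non-zero coefficients of $B(\rho)$
are at least $\frac12$. Hence, apart from $E_V$, the lift of $\rho$ to $V$ is
ramified along at most one curve, and this curve is smooth and transversal to
$E_V$. Let $m$ be the order of $\rho$ around it, with $m=1$ if there is no such
curve. The order of $\rho_E$ around $Q$ divides $km$. The number \eqref{diff} is at
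least $1-\frac1{km}$ if $m\le6$, and at least $\alpha$ otherwise. So $\rho_E$ is
admissible for $(E,{\rm Diff}_E\Theta_1)$. By induction and Lemma~\ref{tube} the
tube group $\Gamma_E\subset\Gamma_z$ is small.

Next take a finite quotient of $\Gamma_z$ and the corresponding normal covering of
the inverse image of $N$ in $Z_1$. The inverse image $E'$ of $E$ is connected,
being a fibre of a modification of a normal germ. It is locally the zero set of one
function on a normal space. If $E'$ were reducible, Grothendieck's connectedness
theorem \cite[XIII, 2.1]{SGA} would give two components meeting in dimension $d-2$,
hence over some divisor $Q\subset E$. But in a connected covering of $V$ branched
along two transversal curves, the inverse image of each curve is irreducible.
Therefore $E'$ is irreducible, which means that $\Gamma_E$ maps onto the finite
quotient.

It follows that $\Gamma_E$ is Zariski dense in $\Gamma_z$. Indeed, suppose that a
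polynomial vanishes on $\Gamma_E$ but not at $g\in\Gamma_z$. Reduction modulo a
suitable maximal ideal of a finitely generated ring then separates $g$ from
$\Gamma_E$ in a finite quotient. Hence $\Gamma_z$ is small.
\end{proof}

\section{Fano pairs of Picard number one}\label{picone}

In this section $(Z,\Theta)$ is a Fano pair of dimension $d$, with $Z$
$\Q$-factorial of Picard number one. Suppose that Proposition~\ref{key} fails for
it. Semisimplification preserves admissibility, so there is an admissible
semisimple $\rho$ with infinite monodromy group $\Gamma$. We distinguish two cases.
\begin{itemize}
\item[(T)] Some element of the monodromy group of some admissible local system has
a transcendental eigenvalue. We then require that $\rho$ have this property.
\item[(A)] All eigenvalues of all admissible local systems are algebraic.
\end{itemize}
Subject to these requirements choose $\rho$ so that $\Delta$ has as few components
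as possible. Write $B=B(\rho)$. Since the Picard number is one, $(Z,B)$ is a Fano
pair.

Braun's theorem \cite[Thm.~2]{Br} states that the orbifold fundamental group of the
smooth locus of a Fano pair with coefficients $1-\frac1m$ is finite. So
$\Delta\ne0$. Fix a component $P$ of $\Delta$.

\subsection{A general surface section}

Let $S$ be the intersection of $d-2$ general very ample divisors. By the Lefschetz
theorem $\rho$ has the same monodromy group on $S$. Let $\tilde C$ be the
normalization of the irreducible curve $C=P\cap S$. We keep the letters
$B,B_0,\Delta$ for the restrictions to $S$.

The surface pair $(S,B_0)$ is klt with coefficients $1-\frac1m$. So each point $s$
has a neighbourhood $V/G_s$, where $V$ is a ball in $\C^2$, the group $G_s$ is
finite, and the branch divisor is $B_0$ with the indices $m$. The inverse image
$\Delta_V$ of $\Delta$ is reduced, and $(V,\alpha\Delta_V)$ is klt. The log
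canonical threshold of a plane curve is at most $\frac23$ at a point of
multiplicity three or more, and equals $\frac12+\frac1j$ for $y^2=x^j$. Since
$\alpha>\frac56$, the curve $\Delta_V$ is empty, smooth, or an ordinary node. The
lift of $\rho$ to $V$ is ramified only along $\Delta_V$, so its monodromy group is
abelian.

A point $Q\in\tilde C$ over $s$ corresponds to a $G_s$-orbit of branches of
$\Delta_V$. Let $k_Q$ be the order of the stabilizer of such a branch. This
stabilizer acts faithfully on the branch, because $C$ is not a component of $B_0$.
Call $Q$ a {\it crossing} if $\Delta_V$ is a node, and a {\it self-crossing} if
moreover both branches lie over $C$. The orbifold degree of the normal bundle of
$\tilde C$ is
\begin{equation}
\nu=C^2-\sum_{\text{self-crossings}}\frac1{k_Q}\,.
\end{equation}
If there are self-crossings over $s$, together they contribute $2/|G_s|$ to this
sum.

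\begin{lem}\label{normal}
$\nu\le0$.
\end{lem}
\begin{proof}
Suppose that $\nu>0$. Let $H$ be a finite quotient of $\Gamma$ and let
$\varphi:S'\to S$ be the corresponding normal Galois covering. Write
$\varphi^*C=e\sum C_i$.

We estimate the part of $e^2\sum_{i\ne j}C_i\cdot C_j$ which lies over a point $s$.
Let $V'$ be the normalization of $V\times_SS'$. It has degree $|H|$ over $V$ and
degree $|G_s|$ over $S'$. Each connected component of $V'$ contains exactly one
curve over each branch of $\Delta_V$. So distinct $C_i$ meet over $s$ only if $s$
comes from a self-crossing. In that case the two branches have intersection number
one in $V$, and the part in question is at most $2|H|/|G_s|$. Since
$(\varphi^*C)^2=|H|\,C^2$, we get
\begin{equation}
e^2\sum_iC_i^2\ge|H|\,\nu>0 .
\end{equation}
The $C_i$ are permuted transitively by $H$, so each has positive square. By the
Hodge index theorem any two of them meet. Their inertia groups then lie in the
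Galois group of one component of $V'$ over $V$, and therefore commute. These
inertia groups are all the conjugates of the image of $\langle A_P\rangle$ in $H$.

The group $\Gamma$ is residually finite, so the normal closure $\Gamma_0$ of $A_P$
in $\Gamma$ is abelian. An abelian normal subgroup of a group with reductive Zariski
closure is diagonalizable. The quasi-unipotent element $A_P$ therefore has finite
order, and $\Gamma_0$ is finite. Divide the Zariski closure of $\Gamma$ by
$\Gamma_0$. The new local system is admissible and semisimple, and it has infinite
monodromy. In case (T) it still has a transcendental eigenvalue, because the
quotient map is an isogeny. Its divisor $\Delta$ has lost the component $P$. This
contradicts the choice of $\rho$.
\end{proof}

\begin{lem}\label{curve}
Through a general point of $P$ there passes a curve $\Sigma_0\subset P$ with small
tube group.
\end{lem}
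\begin{proof}
Adjunction, computed in the charts $V$, gives
\begin{equation}
\deg K_{\tilde C}+\sum_Q\Bigl(1-\frac1{k_Q}\Bigr)=(K_S+B_0)\cdot C+\nu .
\end{equation}
We also have $\Delta\cdot C=\nu+\sum_{\text{crossings}}1/k_Q$. Therefore
\begin{equation}\label{adj}
\deg K_{\tilde C}+\sum_Q\Bigl(1-\frac1{k_Q}\Bigr)+\sum_{\text{crossings}}\frac\alpha{k_Q}
=(K_S+B)\cdot C+(1-\alpha)\nu .
\end{equation}
At a crossing the total coefficient on the left is at least $\alpha$. At any other
point the monodromy group in the chart is generated by $A_P$, so the order of
$\rho_P$ around $Q$ divides $k_Q$. Hence the left side of \eqref{adj} is at least
$\deg(K_{\tilde C}+B(\rho_P|_{\tilde C}))$.

Let $\tilde P$ be a smooth model of $P$ on which the singular divisor of $\rho_P$
has simple normal crossings. The curve $\tilde C$ lies in $\tilde P$ as a general
complete intersection of base point free systems. Cancel the contribution of the
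$d-2$ hypersurfaces to $K_{\tilde C}$ and to $K_S$, and use Lemma~\ref{normal}.
This gives
\begin{equation}
(K_{\tilde P}+B(\rho_P))\cdot\tilde C\le(K_Z+B)\cdot C<0 .
\end{equation}
So $K_{\tilde P}+B(\rho_P)$ is not pseudo-effective. By Lemma~\ref{mori} and the
induction hypothesis, $P$ has a fibration with fibres of positive dimension on
which $\rho_P$ is small. Take a curve through a general point of a general fibre
and apply Lemma~\ref{tube}.
\end{proof}

\subsection{A nef divisor}

We shall use the following results for a smooth projective variety $Y$. In (c) and
(d), $Y^\circ$ is the complement of a simple normal crossing divisor.
\begin{itemize}
\item[(a)] A linear representation of $\pi_1(Y)$ over a field of positive
characteristic defines a morphism from $Y$ to a projective variety, which contracts
exactly the subvarieties with finite monodromy on their normalization
\cite[Thm.~A]{DY}.
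\item[(b)] The same holds for a semisimple representation over a $p$-adic field,
with ``bounded'' in place of ``finite''. This is the Katzarkov--Zuo reduction
\cite{Ey,CDY}.
\item[(c)] Scaling of the Higgs field defines an action of $\C^*$ on the set of
semisimple local systems of a given rank on $Y^\circ$ with unipotent local
monodromy. Its fixed points underlie polarized complex variations of Hodge
structure~\cite{Mo}.
\item[(d)] For such a variation the class $L=\sum_pc_1(F^p)$ of the canonically
extended Hodge bundles is nef. It is numerically trivial only if the variation is
unitary. Its degree on a curve in the boundary is the sum of the corresponding
degrees for the graded pieces of the limit mixed variation along that curve
\cite{CKS,Ka}. (One reduces to real variations by adding the complex conjugate.)
\end{itemize}

\begin{lem}\label{nef}
There are a Galois model $q:Y\to Z$ and a nef divisor $L$ on $Y$, not numerically
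trivial, such that $L\cdot\Sigma=0$ for every curve $\Sigma\subset Y$ with small
tube group.
\end{lem}
\begin{proof}
{\it Case} (T). Take a finitely generated ring containing the entries of the
elements of $\Gamma$ and a transcendental eigenvalue. For a large prime $p$ the
eigenvalue remains transcendental modulo some prime ideal over $p$. The reduction
$\rho'$ of $\rho$ modulo this ideal has infinite image. Every finitely generated
small subgroup of $\Gamma$ has finite image, because finitely generated unipotent
groups in characteristic $p$ are finite.

This applies to the local groups at the boundary points of a normal crossing model
of $Z$, which form finitely many conjugacy classes. Choose a normal subgroup of
finite index in the image of $\rho'$ which meets their images trivially. On the
corresponding Galois model, $\rho'$ is a representation of $\pi_1(Y)$. Let $L$ be
the pull-back of an ample divisor by the morphism of (a).

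{\it Case} (A). Let $Y$ be neat. Consider the semisimple representations of
$\pi_1(Y^\circ)$ of the same rank as $\rho$ with unipotent local monodromy. Their
characters form an algebraic set defined over $\Q$. If it were infinite, one of the
characters would take a transcendental value, and Lemma~\ref{induce} would
contradict (A). So the set is finite. In particular it is acted upon trivially by
the divisible group $\C^*$. By (A) we may take $\rho$ to be defined over a number
field, and by (c) every Galois conjugate of $q^*\rho$ underlies a variation of
Hodge structure. All these conjugates have the same small subgroups.

If one of the conjugates is not unitary, take its class $L$ from (d). Let $\Sigma$
have small tube group. The graded limit variations along $\Sigma$, or the variation
itself if $\Sigma$ meets $Y^\circ$, have semisimple and small monodromy, hence
finite monodromy. Their Hodge filtrations are therefore flat, and $L\cdot\Sigma=0$.

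If all conjugates are unitary, the unipotent local monodromies are trivial and
$Y^\circ=Y$. The infinite group $\rho(\pi_1(Y))$ is bounded at all archimedean
places, so it is unbounded at some finite place. Its small subgroups are finite.
Let $L$ be the pull-back of an ample divisor by the morphism of (b).
\end{proof}

We can now reach a contradiction. Let $H$ be the Galois group of $q$, and put
$L_1=\sum_{h\in H}h^*L$. A curve of $Y$ contracted by $q$ has small tube group by
Lemma~\ref{local}, so $L_1$ has degree zero on it. The divisor $L_1$ comes from
$Y/H$. The negativity lemma for the birational morphism $Y/H\to Z$ gives
$L_1=q^*L_0$ for some $\Q$-divisor $L_0$ on the $\Q$-factorial variety $Z$. This
divisor is nef and not numerically trivial, hence ample. On the other hand, the
curves of $Y$ which dominate a general curve $\Sigma_0$ of Lemma~\ref{curve} have
small tube groups. Thus $L_0\cdot\Sigma_0=0$, which is absurd.

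This proves Proposition~\ref{key} for $\Q$-factorial $Z$ of Picard number one.

\section{General pairs}\label{general}

\subsection{End of the induction}

Let $(Z,\Theta)$ be any Fano pair of dimension $d$, and let $\rho$ be admissible
and semisimple. We must show that its monodromy group is finite.

Choose an effective $T\sim_\Q-(K_Z+\Theta)$ with $(Z,\Theta+T)$ klt. Pass to a small
$\Q$-factorial modification and run a minimal model program for $K_Z+\Theta$. It
ends with a Mori fibre space $g:Z'\to W$. We keep the letters $\Theta,T$ on $Z'$.
The pair $(Z',\Theta+T)$ is klt, $K_{Z'}+\Theta+T\sim_\Q0$, and $T$ is big. If $W$
is a point, Section~\ref{picone} applies.

Otherwise the monodromy group of the general fibre is small by induction. It is a
normal subgroup of a group with reductive closure, hence finite. After dividing by
it, $\rho$ descends to a semisimple quasi-unipotent local system $\rho_W$ on $W$.

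Write $T\sim_\Q g^*T_W+T'$ with $T_W$ ample and $T'$ effective. For small
$\varepsilon>0$ the divisor $\Theta'=\Theta+(1-\varepsilon)T+\varepsilon T'$ gives
a klt pair, and $K_{Z'}+\Theta'\sim_\Q-\varepsilon g^*T_W$. Ambro's canonical
bundle formula \cite[Thm.~4.1 and its proof]{Am} provides a klt pair $(W,\Theta_W)$
with $K_W+\Theta_W\sim_\Q-\varepsilon T_W$, in which $\Theta_W$ is at least the
discriminant of $g$. In particular, suppose that a prime divisor $E\subset Z'$
dominates a prime divisor $P\subset W$ with multiplicity $k$ and has coefficient
$\theta$ in $\Theta'$. Then $P$ has coefficient at least $1-\frac{1-\theta}k$ in
$\Theta_W$.

If $m(E)\ge7$, this coefficient is at least $\alpha$. If $m(E)\le6$, it is at least
$1-\frac1{k\,m(E)}$, while the order of $\rho_W$ around $P$ divides $k\,m(E)$. So
$\rho_W$ is admissible for the Fano pair $(W,\Theta_W)$. By induction its monodromy
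group is finite. Proposition~\ref{key} is proved. \qed

\subsection{Arbitrary local monodromy}

\begin{thm}\label{fano}
Let $(Z,\Theta)$ be a Fano pair and $\rho$ a local system on $Z$. Suppose that the
coefficient in $\Theta$ of every prime divisor $P$ is either at least
$1-\frac1{m(P)}$ or larger than $\frac56$. Then the monodromy group of $\rho$ is
virtually solvable.
\end{thm}
\begin{proof}
Choose $\alpha$ so close to $\frac56$ that $B(\rho)\le\Theta$, and let $Y$ be a neat
model. By the theorems of Jordan and Mal'cev, all virtually solvable subgroups of
$GL_r(\C)$ satisfy one non-trivial group identity. By the Tits alternative no other
subgroup satisfies it. So the representations of $\pi_1(Y^\circ)$ in $GL_r(\C)$
which are not virtually solvable form a Zariski open set.

Esnault and Kerz proved that the quasi-unipotent representations are Zariski dense
among all representations of the fundamental group of a normal variety in a linear
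algebraic group \cite[Thm.~3.2]{EK}. If $\rho$ were not virtually solvable, our open
set would be non-empty, and it would contain a quasi-unipotent $\tau$. By
Lemma~\ref{induce} the local system $q_*\tau$ would be admissible, contrary to
Proposition~\ref{key}.
\end{proof}

\begin{thm}\label{gap}
Let $\rho$ be a local system on a smooth projective variety $Z$. Suppose that for
every fibration of $Z$ with fibres of positive dimension, the constant one
included, the monodromy group of the general fibre is not virtually solvable. Then
\begin{equation}
K_Z+B_6,\qquad B_6=\sum_P\Bigl(1-\frac1{\min(m(P),6)}\Bigr)P,
\end{equation}
is pseudo-effective.
\end{thm}
\begin{proof}
Pseudo-effectivity is preserved by birational push-forward, so we may assume that
the complement of $U$ has simple normal crossings. By Lemma~\ref{mori} and
Theorem~\ref{fano}, $K_Z+B_0+\alpha\Delta$ is pseudo-effective. Let $\alpha$ tend to
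$\frac56$.
\end{proof}

\section{The length of a finite orbit}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $(A_1,\dotsc,A_n)$ be a finite orbit of dimension $\delta$ in a semisimple group
with trivial centre, and let $N_i$ be the order of $A_i$. Then
\begin{equation}
\sum_{i=1}^n\frac1{\min(N_i,6)}\le\delta .
\end{equation}
In particular $n\le6\delta$, and $n\le2\delta$ if the $A_i$ are involutions.
\end{thm}
\begin{proof}
Write $\rho_X=f^*\rho$, where $f:\P^1\times M\dashrightarrow Z$ is a fibration, $Z$
is smooth and projective of dimension $\delta$, and $\rho$ is defined on
$U\subset Z$. A virtually solvable normal subgroup of a Zariski dense subgroup of
$G$ is trivial. So, by the minimality of $\delta$, the local system $\rho$ satisfies
the hypothesis of Theorem~\ref{gap}.

Only finitely many prime divisors $E\subset\P^1\times M$ dominate $M$ and are mapped
into $Z\setminus U$. The $D_i$ are among them, because $A_i\ne1$. The valuation of
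such an $E$ restricts to a multiple of a divisorial valuation of $\C(Z)$. After
blowing up $Z$ outside $U$, we may therefore assume that each $E$ dominates a prime
divisor $P_E\subset Z$, with some multiplicity $k_E$. The monodromy around $E$ is
conjugate to $A_{P_E}^{k_E}$. Put $m_E=m(P_E)$. If $E$ is not one of the $D_i$, this
monodromy is trivial, so $m_E$ divides $k_E$. If $E=D_i$, then $m_E\le k_EN_i$.
Thus
\begin{equation}\label{cost}
\frac{k_E}{\min(m_E,6)}\ge
\begin{cases}1/\min(N_i,6)&\text{if }E=D_i,\\ 1&\text{otherwise.}\end{cases}
\end{equation}

Let $\ell=\P^1\times\{t\}$ be a general line. The map $f$ is regular along $\ell$,
and $\ell$ meets each $E$ transversally at general points of $E$. The vector fields
\begin{equation}
\frac\partial{\partial x}+\sum_i\frac\partial{\partial t_i},\qquad
(x-t_i)\frac\partial{\partial t_i}\quad(i=1,\dotsc,n)
\end{equation}
are tangent to $D$ and generically independent. The first is regular along $\ell$,
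and the others have a simple pole at $x=\infty$. Contraction with them embeds
$\Omega^1(\log D)|_\ell$ in $\O\oplus\O(1)^n$. Consequently every line subsheaf of
$\Omega^\delta(\log D)|_\ell$ has degree at most $\delta$.

Pull-back of forms gives a non-zero map
$f^*K_Z|_\ell\to\Omega^\delta(\log D)|_\ell$. Let $z$ and $w$ be local equations of
$P_E$ and $E$. Then $f^*dz$ is $w^{k_E}$ times a form with a logarithmic pole along
$E$. So our map vanishes to order at least $k_E$ on $\ell\cap E$ if $E$ is one of
the $D_i$, and to order at least $k_E-1$ otherwise. Hence
\begin{equation}
f^*K_Z\cdot\ell+\sum_ik_{D_i}+\sum_{E\not\subset D}(k_E-1)\,E\cdot\ell\le\delta .
\end{equation}
On the other hand,
\begin{equation}
f^*B_6\cdot\ell=\sum_E\Bigl(k_E-\frac{k_E}{\min(m_E,6)}\Bigr)E\cdot\ell .
\end{equation}
Together with \eqref{cost} these give
\begin{equation}
f^*(K_Z+B_6)\cdot\ell+\sum_{i=1}^n\frac1{\min(N_i,6)}\le\delta .
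\end{equation}
The curves $f(\ell)$ sweep out a dense subset of $Z$, so the first term is
non-negative by Theorem~\ref{gap}.
\end{proof}

\begin{exampl}
Pull back the modular local system from the orbifold $(2,3,\infty)$ by the rational
functions of degree six with ramification $(2,2,2)$ and $(3,3)$ over the two cone
points. The six poles of such a function are in general position~\cite{Di}. This
gives a finite orbit in $PGL_2$ with $n=6$ and $\delta=1$. Place $d$ copies of it,
one after another, in the $d$ factors of $PGL_2^d$. A pure braid acts on each copy
through the corresponding six strands, so the orbit is finite. It is pulled back
from a product of $d$ curves and has length $6d$. Thus equality in
Theorem~\ref{main} occurs in every dimension.
\end{exampl}

\subsection{Bounds in terms of the group}

Let now $G$ be simple. A finite orbit is {\it rigid} if, for every $\Lambda$, its
conjugacy class is isolated among the classes fixed by $\Lambda$. It is {\it
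integral} if the traces of $\rho_X$ in the adjoint representation are algebraic
integers.

A rigid integral orbit is of {\it Shimura type} if every Galois conjugate of
$\rho_X$ either has relatively compact image, or underlies a variation of Hodge
structure whose period domain is Hermitian symmetric and whose period map is
generically submersive. For $PGL_2$ all rigid integral orbits are of this
type~\cite{CS}.

Let $a(G)\ge\rank G$ be the largest dimension of a commutative subalgebra of the Lie
algebra of $G$. For example, $a(PGL_r)=\lfloor r^2/4\rfloor$.

\begin{thm}\label{groups}
Consider a finite orbit of length $n$ in a simple group $G$.
\begin{enumerate}
\item If it is not rigid or not integral, then $n\le6\,\rank G$. This applies
whenever some $A_i$ has an eigenvalue in the adjoint representation which is not a
root of unity.
\item If it is not of Shimura type, then $n\le6\,a(G)$.
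\end{enumerate}
\end{thm}
\begin{proof}
1. Zariski density and the conditions $A_i\ne1$ are open. So a non-rigid orbit lies
in an algebraic family of positive dimension, defined over $\overline\Q$, of classes
of finite orbits of the same length. Some member of this family is defined over a
number field and is not integral. A rigid orbit is itself defined over a number
field. In both cases we may therefore assume that $\rho_X$ is unbounded over some
$p$-adic field.

We apply the factorization theorem of Jost and Zuo \cite{JZ}; see also \cite{Kz}. It
concerns a Zariski dense unbounded representation of the fundamental group of a
smooth quasi-projective variety in a simple $p$-adic group. After a finite covering
and a modification, such a representation is pulled back from a variety of
dimension at most the rank of the group. So $\delta\le\rank G$, and
Theorem~\ref{main} gives the bound. By \cite[Thm.~3.2]{EK} a rigid $\rho_X$ is
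quasi-unipotent, which proves the last assertion.

2. By the first part we may assume that the orbit is rigid and integral. Then all
Galois conjugates of $\rho_X$ are rigid, and they underlie variations of Hodge
structure \cite[\S10]{Mo}. They descend to the variety $Z$ of dimension $\delta$
used above. The period map of each of them takes values in a flag variety $G/Q$. If
it is generically submersive, the horizontal distribution is the whole tangent
bundle, and the period domain is Hermitian symmetric or a point. Since the orbit is
not of Shimura type, some conjugate has a period map of generic rank
$e<\dim G/Q$. The image of the differential of a period map is a commutative
subalgebra, so $e\le a(G)$. It remains to prove that $\delta=e$.

A subvariety of positive dimension through a very general point of $Z$ is a general
member of a covering family. Its monodromy group is therefore normalized by a
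subgroup of finite index in the whole monodromy group. It is not trivial, since $Z$
is the base of the Shafarevich map. Hence it is Zariski dense in $G$.

Let $\mathcal P$ be the flat principal $G$-bundle of our conjugate, with its regular
singular algebraic structure. We use the Ax--Schanuel theorem
\cite[Thm.~A]{BCFN}. It concerns an algebraic subvariety
$\mathcal V\subset\mathcal P$ and an irreducible analytic subset $\mathcal W$ of its
intersection with a horizontal leaf. If $\dim\mathcal V<\dim\mathcal W+\dim G$, then
$\mathcal W$ projects into a subvariety whose monodromy is not Zariski dense.

Let $\mathcal V$ be the reduction to $Q$ given by the Hodge filtration. It has
dimension $\delta+\dim Q$. The fibre of the period map through a very general point
lifts to a set $\mathcal W$ of dimension $\delta-e$. The required inequality is
exactly $e<\dim G/Q$. So this fibre has dimension zero, and $\delta=e$.
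\end{proof}

\begin{exampl}
The standard generators of the braid group on $r+1$ strands have a finite orbit
under \eqref{hurwitz}. They form the monodromy of the roots of $h(y)=x$ for a
polynomial $h$ of degree $r+1$, and $h$ is determined up to finitely many choices
and an affine change of $y$ by its critical values. Append the inverse of their
product, and apply the reduced Burau representation with a generic parameter. This
gives a non-rigid finite orbit of length $r+1$ in $PGL_r$. So the first bound has
the right order of growth.
\end{exampl}

\section{Conclusion}

The bound $n\le6\delta$ holds for all finite orbits and cannot be improved for
semisimple groups. Two questions are left open by its application to simple groups.

An orbit of Shimura type can have a dimension which grows with the number of
non-compact Galois conjugates. Our method does not control this number. In rank two
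these are the orbits treated in \cite{LLL,BM}.

For the other rigid integral orbits our bound is quadratic in the rank. By
Theorem~\ref{main} a linear bound would follow if the rank of their period maps were
at most linear in the rank of $G$. We do not know whether this is so.

\end{document}
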